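\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lab}{\operatorname{Lab}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dL}{d_{\mathcal L}}
\newcommand{\dH}{d_{\rm H}}
\newcommand{\A}{\mathcal A}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\eps}{\varepsilon}

\title{The space of equators contains every separable\\ metric space up to quasi-isometry}
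\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polterovich and Shelukhin recently proved that the space of equators on the two-sphere has infinite Hofer diameter and contains quasi-flats of every finite rank. We show that it contains an infinite-dimensional quasi-flat, and with it every separable metric space, with arbitrarily small multiplicative and additive errors. The same holds for the Hamiltonian orbit of any embedded circle in any compact surface. We also construct an infinite-dimensional space of Hofer-Lipschitz quasimorphisms on $\Ham(S^2)$ that vanish on the stabilizer of every equator. The proofs use spectral invariants of link Floer homology in which the action of a chord is shifted by a function of its braid type.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The Lagrangian Hofer metric and the main results}

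Let $(\Sigma,\omega)$ be a compact connected surface with an area form, possibly with boundary. Hamiltonians are smooth functions on $[0,1]\times\Sigma$ that vanish near $\partial\Sigma$. The flow $\phi_H^t$ is defined by $\iota_{X_{H_t}}\omega=-dH_t$, and we write
\[
\phi_H=\phi_H^1,\qquad \norm H=\int_0^1(\max H_t-\min H_t)\,dt.
\]
The associated Hofer metric on $\Ham(\Sigma)$ is denoted by $\dH$. For a smooth embedded circle $C\subset\Int\Sigma$, let $\mathcal L(C)$ be its orbit under $\Ham(\Sigma)$, with the metric
\[
\dL(C',C'')=\inf\{\norm H:\phi_H(C')=C''\}.
\]
When $\Sigma=S^2$ and $C$ bisects the area, $\mathcal L(C)$ is the \emph{space of equators}.

Our model flat is the space $V=C_c^\infty(0,1)$ with the norm $\norm h=\max h-\min h$. The next three statements hold for every $\Sigma$, every $C$ and every $\eps\in(0,1)$.

\begin{theorem}\label{thm:flat}
There is a map $\Psi:V\to\mathcal L(C)$ such that
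\[
(1-\eps)\norm{h-h'}-\eps\le\dL\bigl(\Psi(h),\Psi(h')\bigr)\le\norm{h-h'}
\qquad(h,h'\in V).
\]
\end{theorem}

\begin{corollary}\label{cor:universal}
Every separable metric space $(M,d)$ admits a map $\iota:M\to\mathcal L(C)$ with
\[
\bigl|\dL(\iota(x),\iota(y))-d(x,y)\bigr|\le\eps\,d(x,y)+\eps\qquad(x,y\in M).
\]
\end{corollary}

Below any prescribed scale the additive error disappears, and the flat can be taken to be the orbit of an abelian group.

\begin{theorem}\label{thm:balls}
For every $R>0$ there is a homomorphism $\Phi:V\to\Ham(\Sigma)$ such that
\[
(1-\eps)\norm{h-h'}\le\dL\bigl(\Phi(h)C,\Phi(h')C\bigr)\le\norm{h-h'}
\qquad\text{whenever }\norm{h-h'}\le R.
\]
\end{theorem}

\begin{remark}
By the Arzel\`a--Ascoli theorem, $\mathcal L(C)$ is a countable union of totally bounded sets. It is therefore separable, so Corollary~\ref{cor:universal} covers, up to quasi-isometry, every space that could possibly embed. Also, by Baire's theorem, $\ell^2$ has no bi-Lipschitz embedding in $\mathcal L(C)$, so the additive error in the corollary is necessary. We do not know whether, for equators, the multiplicative error is necessary when $M$ is unbounded.
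\end{remark}

Now let $S^2$ have area one. A circle is \emph{$a$-balanced} if both complementary disks have area at least $a$.

\begin{theorem}\label{thm:qm}
Let $0<a\le1/2$. The Hofer-Lipschitz homogeneous quasimorphisms on $\Ham(S^2)$ that vanish on the stabilizer of every $a$-balanced circle form an infinite-dimensional vector space. All of them are $C^0$-continuous.
\end{theorem}

\begin{corollary}\label{cor:products}
There are $\phi\in\Ham(S^2)$ and $c,c'>0$ such that
\[
\dH(\phi^n,\psi_1\cdots\psi_r)\ge cn-c'\sum_{i=1}^r\bigl(1+h_{\rm top}(\psi_i)\bigr)
\]
for all $n,r\ge1$ and $\psi_1,\dots,\psi_r\in\Ham(S^2)$. In particular, for each $r$, the iterates of $\phi$ escape linearly from the set of products of $r$ autonomous maps.
\end{corollary}

\paragraph{Historical and bibliographical comments:}
The closest earlier work is the solution of the equator problem by Polterovich--Shelukhin \cite{PS26}. Besides infinite diameter, they obtain quasi-isometric embeddings into the space of equators of $F_2$, with its conjugation-invariant word norm, and of each $\mathbb Z^m$. They also prove the case $r=1$ of Corollary~\ref{cor:products}. They had earlier shown that every separable metric space embeds quasi-isometrically in the \emph{group} $\Ham(S^2)$ \cite{PS23}. Infinite-dimensional flats and quasi-flats in spaces of Lagrangians were found by Milinkovi\'c \cite{Mil01}, Usher \cite{Ush13}, Zapolsky \cite{Zap12} and Dawid \cite{Daw24}. For a non-contractible circle in a closed surface, Theorem~\ref{thm:flat} is essentially known from this work; the new case is that of contractible circles. For $L^p$ metrics, the infinite diameter of spaces of contractible circles is due to Brandenbursky--Shelukhin \cite{BS26}.

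Khanevsky \cite{Kha09} used a Hofer-Lipschitz quasimorphism vanishing on a stabilizer to treat diameters of the disk. Whether a nonzero one exists for the equator was left open by Serraille--Trifa \cite{ST26} and by Jia--Webb \cite{JW25}, who proved Theorem~\ref{thm:qm} without the words ``Hofer-Lipschitz''. The argument of \cite{PS26} bypasses this question.

We use the link Floer theory of \cite{CHMSS22}, with its extension in \cite{MaT23,MoT25}. From \cite{PS26} we take the basic observation that a Floer strip pays a definite amount of action for each half twist by which it changes a braid. There it is applied to one selected strip. We apply it to all strips at once and obtain a family of filtrations, much as in the construction of the knot invariant $\Upsilon$ \cite{OSS17}. The comparison of action with index in Section~\ref{sec:radial} and the duality argument in Section~\ref{sec:qm} follow Entov--Polterovich \cite{EP09,EP03}. The chain homotopy in Section~\ref{sec:trunc} is the one behind Usher's bound on boundary depth \cite{Ush13}. Section~\ref{sec:mcg} replaces the decoder of \cite{PS26} by a unitary quasi-representation, in the spirit of Kazhdan \cite{Kaz82} and Rolli \cite{Rol09}, built on the projection complexes of \cite{BBF15,BBFS19}. The gluing of scales in Section~\ref{sec:red} is adapted from Banach space theory \cite{BL08,OO19}.

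\paragraph{Organization of the paper:}
Section~\ref{sec:red} reduces Theorems~\ref{thm:flat} and~\ref{thm:balls} to a displacement estimate, Proposition~\ref{prop:main}, and deduces the corollaries. Section~\ref{sec:floer} constructs the weighted spectral invariants, and Section~\ref{sec:mcg} supplies the group theory. They are combined in Section~\ref{sec:proof} to prove the displacement estimate. Theorem~\ref{thm:qm} is proved in Section~\ref{sec:qm}.

\section{Reductions}\label{sec:red}

\begin{proposition}[Displacement estimate]\label{prop:main}
For every $\Sigma$, $C$ and $\eps\in(0,1)$ there are $\gamma>0$ and linear maps
\[
V\to C_c^\infty(\Int\Sigma),\qquad h\mapsto H_{n,h}\qquad(n\ge1),
\]
with $\norm{H_{n,h}}=\norm h$, whose time-one maps $\phi_{n,h}$ have the following property. If $n_1,\dots,n_4$ are odd multiples of an integer $N\ge1$ and $\sum_i\norm{h_i}\le\gamma N$, then
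\[
\dL\bigl(\phi_{n_1,h_1}\cdots\phi_{n_4,h_4}(C),C\bigr)
\ge(1-\eps)\norm{h_1+\dots+h_4}-\eps.
\]
For each fixed $n$, the functions $H_{n,h}$ Poisson commute.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:balls} assuming Proposition~\ref{prop:main}]
Use the proposition with $\eps/2$, choose $N$ with $\gamma N\ge\max(R,2)$, and put $\Phi(h)=\phi_{N,h}$. This is a homomorphism, so we may assume $h'=0$. The upper bound is clear. If $0<\norm h\le R$, choose an integer $l\ge1$ with $1\le l\norm h\le\gamma N$. Then
\[
l\,\dL(\Phi(h)C,C)\ge\dL(\Phi(lh)C,C)\ge(1-\eps/2)\,l\norm h-\eps/2\ge(1-\eps)\,l\norm h.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat} assuming Proposition~\ref{prop:main}]
Fix a large odd integer $B$ and an integer $N_0\ge2B^2/\gamma$. The functions
\[
\chi_i(r)=\max\bigl\{0,\,1-|\log_B\max(r,1)-i|\bigr\},\qquad i\ge0,
\]
form a partition of unity on $[0,\infty)$. Put
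\[
\Phi(h)=\prod_{i\ge0}\phi_{N_0B^i,\ \chi_i(\norm h)h},
\]
with the factors in increasing order of $i$. At most two factors are nontrivial.

Let $r=\norm h\ge r'=\norm{h'}$. Bi-invariance of $\dH$ gives
\begin{align*}
\dH(\Phi(h),\Phi(h'))&\le\sum_i\norm{\chi_i(r)h-\chi_i(r')h'}\\
&\le\norm{h-h'}+r'\sum_i|\chi_i(r)-\chi_i(r')|
\le\Bigl(1+\frac2{\log B}\Bigr)\norm{h-h'}.
\end{align*}
The last step uses $r'\log(r/r')\le r-r'$ when $r'>0$.

For the lower bound, suppose first that $h'=0$ or $r'\ge r/B$. Put $i=\lfloor\log_B\max(r,1)\rfloor$ and $N=N_0B^{\max(i-1,0)}$. Then $\Phi(h')^{-1}\Phi(h)$ is a product of at most four maps $\phi_{n_j,h_j}$, each $n_j$ is an odd multiple of $N$, and
\[
\sum_jh_j=h-h',\qquad\sum_j\norm{h_j}=r+r'\le2B^{i+1}\le\gamma N.
\]
Hence $\dL(\Phi(h)C,\Phi(h')C)\ge(1-\eps)\norm{h-h'}-\eps$.

If $r'<r/B$, then $r'\le\norm{h-h'}/(B-1)$. The case just treated and the bound $\dL(\Phi(h')C,C)\le r'$ give
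\[
\dL(\Phi(h)C,\Phi(h')C)\ge(1-\eps)r-\eps-r'
\ge\Bigl(1-\eps-\frac2{B-1}\Bigr)\norm{h-h'}-\eps.
\]
Run this construction with $\eps/2$ and sufficiently large $B$, and set $\Psi(h)=\Phi\bigl(h/(1+2/\log B)\bigr)C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:universal} assuming Theorem~\ref{thm:flat}]
By the Banach--Mazur theorem, $M$ embeds isometrically in $C[0,1]$, and hence in $C_0(0,1/2)$, with the supremum norm. Odd reflection about $1/2$ followed by division by two embeds the latter space isometrically in the completion of $V$. Move each image point by less than $\eps/4$ into $V$, and apply Theorem~\ref{thm:flat} with $\eps/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:products} assuming Theorem~\ref{thm:qm}]
Take a $1$-Lipschitz quasimorphism $\mu\ne0$ from the theorem, with defect $D$, and a map $\phi$ with $\mu(\phi)>0$. Let $C$ be an equator. Since $\dL(\psi C,C)$ is the Hofer distance from $\psi$ to the stabilizer of $C$, it is at least $|\mu(\psi)|$. By homogeneity,
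\[
|\mu(\psi)|\le\lim_{n\to\infty}\frac{\dL(\psi^nC,C)}n\le K\,h_{\rm top}(\psi).
\]
The second inequality, with a universal $K$, is due to Humili\`ere \cite[Proposition~3.1.10]{Hum17}; see also \cite[\S8.2]{PS26}. Thus $\dH(\phi^n,\psi_1\cdots\psi_r)\ge n\mu(\phi)-K\sum_ih_{\rm top}(\psi_i)-rD$.
\end{proof}

Let $\hS$ be the closed surface obtained by attaching a disk to each boundary circle of $\Sigma$, and let $g$ be its genus. We extend $\omega$ to an area form on $\hS$, and extend Hamiltonians by zero.

\begin{proof}[Proof of Proposition~\ref{prop:main} when $C$ is non-contractible in $\hS$]
This is a standard covering argument. Choose a thin annulus $(0,b)\times\mathbb R/\mathbb Z\subset\Int\Sigma$, with $\omega=dp\wedge d\theta$, whose core meets $C$ minimally and nontrivially in $\hS$, and which meets $C$ in segments $\theta=\mathrm{const}$. Put $H_{n,h}=h(p/b)$ for all $n$. It suffices to show that $\phi_\Theta(C)=\phi_{n,h}(C)$ implies $\norm\Theta\ge\norm h$.

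Pass to the annular cover of $\hS$ associated with $C$, and fix a closed lift $\widetilde C$. The lifts of the annulus that meet $\widetilde C$ are finitely many strips, each crossing it once. By Moser's argument the cover can be identified with $T^*S^1$ so that $\widetilde C$ is the zero section and the lines $p=\mathrm{const}$ in these strips are fibers. The lift of $\phi_{n,h}$ takes $\widetilde C$ to the graph of $du$, where $\max u-\min u=\norm h$. The lift of $\phi_\Theta$ takes it to the same curve, because distinct lifts are disjoint while two exact circles in $T^*S^1$ intersect. Subtract $\min\Theta_t$ from the lifted Hamiltonian and cut it off far away. The claim follows, since the Hofer distance from the zero section to the graph of $du$ is $\max u-\min u$ \cite{Mil01}.
\end{proof}

From now until the end of Section~\ref{sec:proof}, $C$ is contractible in $\hS$. After rescaling, $\Sigma$ has area one.

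\section{Input from Floer theory}\label{sec:floer}

\subsection{The link}\label{sec:link}

Let $a$ and $1-a$ be the areas of the two components of $\Sigma\setminus C$. There are arbitrarily large integers $m\ge\max(g,5)$ such that $(m+1)a\notin\mathbb Z$ and $l=\lfloor(m+1)a\rfloor$ lies in $[2,m-2]$. Fix one, and choose $q>1/(m+1)$ with
\[
lq<a,\qquad(m-l)q<1-a.
\]
In $\Int\Sigma\setminus C$, choose disjoint circles $\alpha_1,\dots,\alpha_g$ whose complement in $\hS$ is connected and planar. Away from these circles and from $C$, choose disjoint closed disks $D_1,\dots,D_m\subset\Int\Sigma$ of area $q$, with $l$ of them on one side of $C$ and $m-l$ on the other.

Give the disks attached to $\partial\Sigma$ such small area that $a_0=\operatorname{area}(\hS)-mq$ is less than $q$. Define $\eta>0$ by
\begin{equation}\label{eq:eta}
a_0+2\eta(m+2g-1)=q.
\end{equation}
The link $L=\bigcup\partial D_j\cup\bigcup\alpha_i$ has $k=m+g$ components. Let $X=\Sym^k(\hS)$, let $\Delta\subset X$ be the diagonal, and let $T=\Sym(L)\subset X\setminus\Delta$.

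Equation \eqref{eq:eta} says that $L$ is $\eta$-monotone: for a disk $u$ with boundary on $T$, the quantity $\omega(u)+\eta(u\cdot\Delta)$ is $q/2$ times the Maslov index. The Floer cohomology $HF$ of $T$, with this modified area in the Novikov weights, is defined and is a nonzero unital ring. For $g=0$ this is \cite[\S6]{CHMSS22}. For the present links in positive genus see \cite[\S2, Propositions~2.1 and~2.3]{MoT25} and \cite{MaT23}.

We use the sign conventions of \cite[\S3.2]{PS26}. A \emph{chord} of $H$ is a path $x(t)=\phi_H^t(x(0))$ in $X\setminus\Delta$ with both ends on $T$. Fix a base configuration $P\in T$. A \emph{cap} $\hat x$ is a homotopy in $X$ from the constant path at $P$ to $x$, through paths with ends on $T$. Its action is
\[
\A(\hat x)=\int_0^1\sum_{y\in x(t)}H_t(y)\,dt-\omega(\hat x)-\eta(\hat x\cdot\Delta).
\]

For a nondegenerate chord, form a loop of Lagrangian planes along the boundary of the cap as follows. Use the tangent planes of $T$ along the two sides, the linearized flow along $x$, and at $x(1)$ a positive rotation through an angle less than $\pi$ in each of the $k$ factors. Let $\ind(\hat x)$ be the Maslov index of this loop. By monotonicity,
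\begin{equation}\label{eq:recap}
\A(\hat x)+\tfrac q2\ind(\hat x)\quad\text{is independent of the cap.}
\end{equation}
For nondegenerate $H$, the capped chords, with caps of equal action identified, form a basis over $\mathbb C$ of the Floer complex $CF(H)$. It is graded by $\ind$ and finite-dimensional in each degree, so we need no completion. Continuation identifies its cohomology with $HF$, and the unit $1\in HF$ has degree zero. For a $C^2$-small autonomous Hamiltonian, the short chords with their short caps have indices between $0$ and $k$.

Hamiltonians form a group under $(H\#H')_t=H_t+H'_t\circ(\phi_H^t)^{-1}$. The inverse of $H$ is denoted by $\overline H$.

\subsection{Labels and the Floer operations}

Let $G=\Mod(\hS,P)$, with permutations of $P$ allowed. Let $d_G$ be the word metric with respect to all Dehn twists and all half twists. It is bi-invariant, and the generators fall into finitely many conjugacy classes. In particular, every quasimorphism on $G$ is Lipschitz for $d_G$. For subsets, $d_G$ denotes the least distance between their elements.

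Let $\Pi\subset G$ be generated by the classes that push a marked point around its circle $\alpha_i$. Pushing around $\partial D_j$ gives the trivial class, so $\Pi$ consists of all classes obtained by pushing $P$ along loops in $T$.

Given a chord $x$ of $H$, choose diffeomorphisms $\Gamma_0,\Gamma_1$ with $\Gamma_0(P)=x(0)$ and $\Gamma_1(x(1))=P$, each the end of an isotopy that preserves $L$ and is supported in a thin collar of $L$. The \emph{label} of $x$ is the double coset
\[
\beta_x=\Pi\,[\Gamma_1\phi_H\Gamma_0]\,\Pi\subset G.
\]
Equivalently, close $x$ by paths in $T$ and push $P$ along the resulting loop. Let $\Lab(H)\subset G$ be the union of the labels of all chords of $H$. By compactness of $T$, each chord of a sufficiently small smooth perturbation $H'$ of $H$ is close to a chord of $H$. Hence
\begin{equation}\label{eq:stable}
\Lab(H')\subset\Lab(H).
\end{equation}

\begin{proposition}\label{prop:ops}
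For nondegenerate Hamiltonians the following hold, with an arbitrarily small additive error in \textup{(ii)--(iv)}.
\begin{enumerate}
\item[\textup{(i)}] If $\hat y$ occurs in $\partial\hat x$, then $\A(\hat y)+\eta\,d_G(\beta_x,\beta_y)\le\A(\hat x)$.
\item[\textup{(ii)}] The continuation map $CF(H)\to CF(H')$ satisfies the same inequality with $k\int_0^1\max(H'_t-H_t)\,dt$ added on the right.
\item[\textup{(iii)}] The composite $CF(H)\to CF(H')\to CF(H)$ is homotopic to the identity by a chain homotopy that satisfies the same inequality with $k\norm{H-H'}$ added on the right.
\item[\textup{(iv)}] If $\hat z$ occurs in the image of $\hat x\otimes\hat y$ under the product $CF(H)\otimes CF(H')\to CF(H\#H')$, then
\[
\A(\hat z)+\eta\,d_G(\beta_z,\beta_x\beta_y)\le\A(\hat x)+\A(\hat y).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The operations are those of \cite[\S6]{CHMSS22}. We retain the diagonal term in their action estimates, as is done for continuation strips in \cite[\S3.3 and Lemma~4.1]{PS26}.

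The function induced by $H_t$ on $X$ is interpolated, very near $\Delta$, to $k$ times the mean value of $H_t$. With a common cutoff, the difference of the functions obtained from $H'$ and $H$ lies between $k\min(H'_t-H_t)$ and $k\max(H'_t-H_t)$. Each operation counts maps $u$ from a disk with boundary punctures to $X$. These maps are holomorphic near $\Delta$, and their boundaries and ends avoid $\Delta$. Thus $r=u\cdot\Delta$ is a sum of positive local contributions. The output cap is obtained by gluing $u$ to the input caps. The usual energy estimates therefore give (i)--(iv) with $r$ in place of the distance $d_G$.

It remains to bound that distance by $r$. A \emph{marking} of a configuration $y\in X\setminus\Delta$ is an isotopy class of orientation-preserving diffeomorphisms $(\hS,P)\to(\hS,y)$. Markings are transported along paths, and transport around a meridian of $\Delta$ changes a marking by a half twist. After a perturbation, $u$ meets $\Delta$ transversally in exactly $r$ smooth points. So transport around its boundary changes a marking by a product of $r$ half twists.

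Transporting the identity from $P$ within $T$ gives a preferred set of markings over $T$. Composing with a map $\phi$ gives preferred markings over $\phi(T)$. The label $\beta_x$ consists of the classes $\mathfrak m_0^{-1}\mathfrak m_1$, where $\mathfrak m_0$ and $\mathfrak m_1$ are markings of $x(1)$ preferred for $T$ and for $\phi_H(T)$, respectively. Going once around a strip thus gives $d_G(\beta_x,\beta_y)\le r$.

The product counts triangles with sides on $T$, $\phi_H(T)$ and $\phi_H\phi_{H'}(T)$. The preferred markings of the first and second sides differ by $\beta_x$, those of the second and third by $\beta_y$, and those of the first and third by $\beta_z$. Going once around the triangle gives $d_G(\beta_z,\beta_x\beta_y)\le r$.
\end{proof}

\subsection{Weighted spectral invariants}

A \emph{weight} is a function $w:G\to\mathbb R$ that is $\eta$-Lipschitz for $d_G$ and constant on double cosets of $\Pi$. The \emph{$w$-level} $\lambda_w(\xi)$ of a chain $\xi$ is the maximum of
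\[
\A(\hat x)+w(\beta_x)
\]
over the generators occurring in $\xi$. By Proposition~\ref{prop:ops}(i), the differential does not raise this level. For a homogeneous class $e\in HF$, put
\[
c_w(e;H)=\min\{\lambda_w(\xi):\xi\in CF(H)\text{ is a cycle representing }e\},
\qquad c_w(H)=c_w(1;H).
\]
By (ii), these numbers do not depend on the auxiliary data, extend continuously to degenerate $H$, and satisfy
\begin{equation}\label{eq:lip}
k\int_0^1\min(H_t-H'_t)\,dt\le c_w(H)-c_w(H')\le k\int_0^1\max(H_t-H'_t)\,dt.
\end{equation}
Adding a constant to $w$ adds it to $c_w$. For $w=0$ we recover $k$ times the link spectral invariant. Since $\Lab(0)=\Pi$, it follows that $c_w(0)=w(1)$.

\begin{lemma}\label{lem:triangle}
Let $r\ge1$, and let $w,w_1,\dots,w_r$ be weights such that $w(b_1\cdots b_r)\le\sum_iw_i(b_i)$ for all $b_i\in\Lab(H_i)$. Then
\[
c_w(e_1\cdots e_r;H_1\#\cdots\#H_r)\le\sum_ic_{w_i}(e_i;H_i).
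\]
\end{lemma}

\begin{proof}
By \eqref{eq:stable} we may assume that the $H_i$ are generic. Multiply cycles of minimal level. Iterating Proposition~\ref{prop:ops}(iv) and using bi-invariance of $d_G$, each generator $\hat z$ of the product satisfies
\[
\A(\hat z)+\eta\,d_G(\beta_z,b_1\cdots b_r)\le\sum_i\A(\hat x_i),
\]
up to an arbitrarily small error, for some generators $\hat x_i$ of the factors and some $b_i\in\beta_{x_i}$. Since $w$ is $\eta$-Lipschitz, $\lambda_w(\hat z)\le\sum_i\lambda_{w_i}(\hat x_i)$ up to the same error.
\end{proof}

The case $r=1$ says that $c_w(H)$ is monotone in $w$ and depends only on the restriction of $w$ to $\Lab(H)$.

Let $\mathcal S\subset G$ be the stabilizer of the isotopy class of $C$. It contains $\Pi$, so
\[
w_C=\tfrac\eta2\,d_G(\,\cdot\,,\mathcal S)
\]
is a weight. It is invariant under inversion, subadditive, and constant on double cosets of $\mathcal S$.

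\begin{lemma}\label{lem:distance}
For every $H$,
\[
k\,\dL(\phi_H(C),C)\ge-c_{-w_C}(H)-c_{-w_C}(\overline H).
\]
\end{lemma}

\begin{proof}
Suppose $\phi_\Theta(C)=\phi_H(C)$, and put $S=\overline H\#\Theta$. Both $\phi_S$ and the collar maps $\Gamma_i$ preserve $C$, so $\Lab(S)\subset\mathcal S$. Lemma~\ref{lem:triangle} gives
\[
c_{-w_C}(\Theta)\le c_{-w_C}(H)+c_0(S),\qquad
c_0(S)=c_{-w_C}(S)\le c_{-w_C}(\overline H)+c_{w_C}(\Theta).
\]
The second inequality uses $-w_C(bb')\le-w_C(b)+w_C(b')$. On the other hand, \eqref{eq:lip} gives $c_{-w_C}(\Theta)-c_{w_C}(\Theta)\ge-k\norm\Theta$. Combine the three inequalities and take the infimum over $\Theta$.
\end{proof}

\subsection{Key observation: truncating a weight}\label{sec:trunc}

We will be able to estimate $c_w$ for weights that grow linearly along Dehn twists. The next lemma lets us raise such a weight wherever it is very negative. This will make it comparable with $-w_C$.

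\begin{lemma}[Truncation Lemma]\label{lem:trunc}
Let $M>k\norm H$, and let $w,w_1,w_2$ be weights with
\[
w_1\le w,\qquad w_2(1)\le w(1)-M,\qquad\min(w_1,w_2)\le w-M.
\]
Then $c_{\max(w_1,w_2)}(H)\le c_w(H)$.
\end{lemma}

\begin{proof}
We may assume that $H$ is nondegenerate. Let $\xi$ represent the unit with $\lambda_w(\xi)=c=c_w(H)$. Choose a small nondegenerate $H_0$ with $\Lab(H_0)=\Pi$ and $k\norm{H-H_0}<M$. Let $\xi'$ be the image of $\xi$ under $CF(H)\to CF(H_0)\to CF(H)$.

On $CF(H_0)$ we have $\lambda_{w_2}\le\lambda_w-M$. Apply Proposition~\ref{prop:ops}(ii) with $w$ to the first map and with $w_2$ to the second. This gives $\lambda_{w_2}(\xi')\le c$. By (iii), $\xi-\xi'=\partial\upsilon$ with $\lambda_w(\upsilon)\le c+M$.

The third hypothesis shows that each generator in $\upsilon$ has $w_1$-level or $w_2$-level at most $c$. So $\upsilon=\upsilon_1+\upsilon_2$ with $\lambda_{w_i}(\upsilon_i)\le c$. The cycle
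\[
\xi-\partial\upsilon_1=\xi'+\partial\upsilon_2
\]
represents the unit. The left side has $w_1$-level at most $c$, and the right side has $w_2$-level at most $c$.
\end{proof}

\subsection{Radial Hamiltonians}\label{sec:radial}

Fix $q'$ with $q<q'<1/m$. Let $\mathbb D$ be the round disk of area $mq'$, with coordinates $p\in[0,mq']$ and $\theta\in\mathbb R/\mathbb Z$ such that $\omega=dp\wedge d\theta$. Put $I_j=((j-1)q',jq')$. Each rectangle $I_j\times(0,1)$ contains a smooth disk of area $q$ that is convex in these coordinates.

Embed $\mathbb D$ symplectically in $\Int\Sigma\setminus\bigcup\alpha_i$ so that these $m$ disks become $D_1,\dots,D_m$. This is possible because the Hamiltonian group of a connected surface acts transitively on ordered tuples of disjoint closed disks with given areas. The position of $\mathbb D$ relative to $C$ is irrelevant.

Let $\tau_j\in G$ be the Dehn twist about $\{p=jq'\}$, with $\tau_0=1$. Fix the handedness so that $J_j=\tau_j\tau_{j-1}^{-1}$ pushes the marked point on $\partial D_j$ once around the annulus $\{p\in I_j\}$ in the positive direction. Put
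\[
s_j=jq-2\eta(j-1),\qquad1\le j\le m.
\]
Then $s_j\in I_j$. Indeed $s_j<jq'$, and \eqref{eq:eta} gives
\[
s_j-(j-1)q'\ge a_0-(j-1)(q'-q)>0,
\]
because $a_0\ge1-mq>m(q'-q)$.

\begin{lemma}\label{lem:radial}
Let $h\in C_c^\infty(I_1\cup\dots\cup I_m)$, and let $H$ equal $h(p)$ on $\mathbb D$ and zero elsewhere. Let $t_1,\dots,t_m$ satisfy $s_j+t_j\in I_j$, and let $w$ be a weight with
\[
w(J_1^{l_1}\cdots J_m^{l_m})\le\sum_jl_jt_j\qquad(l_1,\dots,l_m\in\mathbb Z).
\]
Then $c_w(H)\le\sum_jh(s_j+t_j)+9$.
\end{lemma}

\begin{proof}
Choose a compact interval $I_j'\subset I_j$ containing $p(D_j)$ and $s_j+t_j$. Add to $h$ a large multiple of $(p-s_j-t_j)^2$, cut off in $I_j\setminus I_j'$. This leaves the right side unchanged and, by \eqref{eq:lip}, does not decrease the left side. So we may assume that $h$ is convex on each $I_j'$.

A chord of $H$ has a constant strand on each $\alpha_i$. For each $j$ it has a strand from $\partial D_j$ to itself, which follows a circle $p=p_j\in I_j'$ with angular speed $h'(p_j)$. Close this strand, by two embedded arcs of $\partial D_j$, to a loop $\gamma_j$ based at the marked point. If $l_j$ is its winding number, then
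\begin{equation}\label{eq:winding}
|l_j-h'(p_j)|<1,
\end{equation}
and the label of the chord is represented by $J_1^{l_1}\cdots J_m^{l_m}$. Cap each $\gamma_j$ inside $\mathbb D$, and cap the constant strands by arcs of the $\alpha_i$.

Every chord $x$ of a small nondegenerate perturbation of $H$ is close to such a chord. Give it the nearby cap $\hat x$. We estimate its area, its intersection with $\Delta$ and its index, omitting terms that tend to zero with the perturbation.

\emph{Area.} The form $(p-p_j)\,d\theta$ vanishes along the $j$th strand, and $\theta$ has total variation at most two on each closing arc. Hence
\[
\Bigl|\omega(\hat x)-\sum_jl_jp_j\Bigr|\le4mq'<4.
\]

\emph{Diagonal.} In a holomorphic coordinate $z$ on the interior of $\mathbb D$, the diagonal is cut out by $\prod_{i<j}(z_j-z_i)^2$. For $i<j$, the loop $\gamma_i$ lies in a disk around which $\gamma_j$ winds $l_j$ times. Hence
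\[
\hat x\cdot\Delta=2\sum_j(j-1)l_j.
\]

\emph{Index.} The elementary symmetric functions of the $z_j$ are coordinates on the symmetric product. The square of their Jacobian is $\prod_{i<j}(z_j-z_i)^2$. Consequently $\ind(\hat x)$ equals $\hat x\cdot\Delta$ plus the sum of the Maslov indices of the $k$ loops of lines on the surface. A strand near $\alpha_i$ contributes $0$ or $1$. Along $\gamma_j$, the line field $\partial_\theta$ has Maslov index $2l_j$. Relative to it, our line turns by at most $2\pi$ on each closing arc, by convexity. It turns by less than $\pi$ along the strand, where the linearized flow is a shear fixing $\partial_\theta$, and by less than $\pi$ in the final rotation. So the $j$th contribution is within $6$ of $2l_j$, and
\[
\Bigl|\ind(\hat x)-2\sum_jjl_j\Bigr|\le6m+g\le7m.
\]

By \eqref{eq:recap} and $mq<1$, a cap of $x$ of index zero has $w$-level at most
\[
\sum_j\bigl(h(p_j)+l_j(s_j+t_j-p_j)\bigr)+4+\tfrac72.
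\]
By \eqref{eq:winding}, replacing $l_j$ by $h'(p_j)$ changes this by at most $mq'<1$. The $j$th summand is then the value at $s_j+t_j$ of a tangent line of $h$. By convexity it is at most $h(s_j+t_j)$. Thus every generator of degree zero obeys the asserted bound.
\end{proof}

\section{Twists, projections, and a unitary quasi-representation}\label{sec:mcg}

Let $\mathcal Z\subset G$ be the abelian group generated by $\tau_1,\dots,\tau_m$. In this section we find $f\in G$ such that conjugation by high powers of $f$ moves $\mathcal Z$ away from $\mathcal S$, in the sense of Lemma~\ref{lem:transverse}.

\subsection{An axis and a quasimorphism}

Let $W$ be the complement in $\hS$ of thin annular neighborhoods of the $\alpha_i$, chosen disjoint from $\mathbb D$ and $C$. On the sphere, $W=\hS$. Choose a product $f_0$ of Dehn twists about curves in $W$ that is pseudo-Anosov on the marked surface $W$ \cite[\S14.1]{FM12}. The curve graph $\mathcal C(W)$ is hyperbolic, and $f_0$ acts on it loxodromically \cite{MM99}.

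Let $G_0\subset G$ consist of the classes that preserve $W$ and the unordered pair of fixed points of $f_0$ at infinity. It acts on $W$ through a virtually cyclic group, and each component of $\hS\setminus W$ is an annulus with one marked point. Hence each element of $G_0$ has a nonzero power in the abelian group generated by $f_0$ and the twists about $\partial W$. Note that $\Pi\subset G_0$, and that $\Pi$ commutes with every class supported in $W$.

We use the following result of Bestvina--Bromberg--Fujiwara \cite[\S4.1]{BBF16}. Consider finitely many pure mapping classes, each a Dehn twist or a pseudo-Anosov class on a connected subsurface. Assume that none has a nonzero power conjugate to its inverse, which is automatic for twists, and that no two have conjugate nonzero powers. Then the values of a homogeneous quasimorphism on them can be prescribed arbitrarily.

In our case the curves of $\partial W$ are nonseparating, while the circles $\{p=jq'\}$ are separating. The only conjugacies between the nontrivial $\tau_j$ are $\tau_j\sim\tau_{m-j}$ when $g=0$. If the pseudo-Anosov component of $f_0$ has a power conjugate to its inverse, every homogeneous quasimorphism vanishes on it; otherwise we prescribe the value zero. We also prescribe zero on nonseparating twists. We obtain a homogeneous quasimorphism $Q$ on $G$ with
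\[
Q|_{G_0}=0,\qquad Q(\tau_j)=\max\{\min(j,m-j)-1,\,0\}.
\]
The numbers $v_j=Q(J_j)$ lie in $\{0,\pm1\}$, and at most three of them vanish. Since $Q$ is additive on commuting elements, $Q(J_1^{l_1}\cdots J_m^{l_m})=\sum_jl_jv_j$.

It is convenient to replace $Q$ by
\[
\psi(b)=\tfrac12\Bigl(\sup_{G_0bG_0}Q+\inf_{G_0bG_0}Q\Bigr).
\]
This function is at bounded distance from $Q$, so it is a quasimorphism. It is constant on double cosets of $G_0$ and satisfies $\psi(b^{-1})=-\psi(b)$.

\subsection{Standard paths}

Let $Y_0\subset\mathcal C(W)$ be the $G_0$-orbit of a vertex. It is a quasi-axis of $f_0$ with stabilizer $G_0$. Let $\mathbf Y$ be the set of its $G$-translates, which we call \emph{axes}. Each axis $Y$ lies in the curve graph of a translate $W_Y$ of $W$, its \emph{support}.

The only essential curves that do not cut $W_Y$ are its boundary curves. So $W_Y$ is cut by every essential separating curve, and by the boundary of every other translate of $W$. For a multicurve $c$ cutting $W_Y$, let $\pi_Y(c)$ be its subsurface projection to $\mathcal C(W_Y)$, followed by nearest-point projection to $Y$. This set has uniformly bounded diameter \cite{MM00}. For an axis $Y'\ne Y$, let $\pi_Y(Y')$ be the nearest-point projection if the supports agree, and $\pi_Y(\partial W_{Y'})$ otherwise. Write $d_Y(\cdot,\cdot)$ for the diameter of the union of two projections.

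\begin{lemma}\label{lem:axioms}
There is $K_0$ with the following properties, for all distinct axes $Y,Y',Y''$.
\begin{enumerate}
\item[\textup{(P0)}] $\operatorname{diam}\pi_Y(Y')\le K_0$.
\item[\textup{(P1)}] At most one of $d_Y(Y',Y'')$, $d_{Y'}(Y,Y'')$, $d_{Y''}(Y,Y')$ exceeds $K_0$.
\item[\textup{(P2)}] For fixed $Y',Y''$, only finitely many $Y$ have $d_Y(Y',Y'')>K_0$.
\end{enumerate}
Moreover, $d_Y(Y_0,bY_0)\le K_0$ for all $b\in\mathcal S\cup\mathcal Z$ and $Y\ne Y_0,bY_0$.
\end{lemma}

\begin{proof}
For axes with a common support, (P0) is the weak proper discontinuity of pseudo-Anosov classes \cite{BF02}. In a hyperbolic graph, a large projection to an axis forces a geodesic to fellow travel with that axis. This gives (P1) and (P2) within one support \cite{BBF15}. It also gives their versions for vertices $c,c'$ of its curve graph: $\min\{d_Y(Y',c),d_{Y'}(Y,c)\}$ is uniformly bounded, and $d_Y(c,c')$ exceeds a uniform constant for only finitely many $Y$.

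For different supports, (P0) was noted above. If all three supports differ, (P1) follows from Behrstock's inequality \cite{Beh06}. If $W_Y=W_{Y'}\ne W_{Y''}$, then $\pi_{Y''}(Y)=\pi_{Y''}(Y')$, and the version for vertices bounds one of the other two numbers. For (P2), only finitely many subsurfaces see a large distance between $\partial W_{Y'}$ and $\partial W_{Y''}$ \cite{MM00}. Each of these, as well as $W_{Y'}$ and $W_{Y''}$, contributes finitely many axes.

For the last assertion, let $c$ be $C$ or $\{p=2q'\}$. Both are essential separating curves in $W$. The number $d_Y(Y_0,c)$ is bounded independently of $Y\ne Y_0$. If $W_Y=W$, this follows from (P0), since nearest-point projections are uniformly coarsely Lipschitz. Otherwise it holds because $c$ is disjoint from $\partial W$. If $bc=c$, then $d_Y(Y_0,bY_0)\le d_Y(Y_0,c)+d_{b^{-1}Y}(c,Y_0)$ is bounded too.
\end{proof}

We now quote Bestvina--Bromberg--Fujiwara--Sisto \cite[Theorem~4.1, Proposition~2.3, Lemma~2.4, Corollary~2.5 and Lemma~3.6]{BBFS19}. Given (P0)--(P2), the functions $d_Y$ can be changed equivariantly by a bounded amount so that the following holds for every large $K$. The finite set
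\[
[Y',Y'']=\{Y',Y''\}\cup\{Y:d_Y(Y',Y'')>K\}
\]
has a natural total order from $Y'$ to $Y''$, which is equivariant and is reversed when the ends are exchanged. These \emph{standard paths} have three properties.
\begin{enumerate}
\item[(a)] A subpath of a standard path is standard.
\item[(b)] At most two vertices of $[Y',Y'']$ lie outside $[Y',Y]\cup[Y,Y'']$.
\item[(c)] If consecutive terms of $Y_1,\dots,Y_n$ are distinct and $d_{Y_i}(Y_{i-1},Y_{i+1})>K$ for $1<i<n$, then these axes occur in this order in $[Y_1,Y_n]$.
\end{enumerate}
An \emph{edge} is a pair of consecutive vertices of a standard path. By Lemma~\ref{lem:axioms}, we can fix $K$ so large that
\begin{equation}\label{eq:oneedge}
[Y_0,bY_0]\text{ has at most one edge for every }b\in\mathcal S\cup\mathcal Z.
\end{equation}

Put $\psi(bY_0,b'Y_0)=\psi(b^{-1}b')$. This function of two axes is well defined, $G$-invariant and antisymmetric. Since $Q(\tau_2)=1$, some power $u$ of $\tau_2$ has $\psi(u)>0$. Then $(Y_0,uY_0)$ is an edge. Call its translates \emph{positive} and their reverses \emph{negative}. No edge is both, as the sign of $\psi$ shows.

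Define $f=uf_0^s$ with $s$ so large that
\[
d_{Y_0}(f^{-1}Y_0,fY_0)=d_{Y_0}(f_0^{-s}u^{-1}Y_0,uY_0)>K.
\]
By (a) and (c),
\begin{equation}\label{eq:fpath}
[Y_0,f^nY_0]=(Y_0,fY_0,\dots,f^nY_0)\text{ consists of }n\text{ positive edges.}
\end{equation}

\subsection{The separation estimate}

For $N\ge1$, let $\mathcal B_N$ be the set of products
\begin{equation}\label{eq:BN}
b_0\prod_{i=1}^4f^{n_i}z_if^{-n_i},\qquad b_0\in\Pi,\quad z_i\in\mathcal Z,
\end{equation}
in which every $n_i$ is a positive odd multiple of $N$. Since $\Pi$ commutes with $f$ and $\mathcal Z$, this set is a union of double cosets of $\Pi$.

\begin{lemma}\label{lem:transverse}
There is a constant $A$ such that, for all $N\ge1$ and $b\in G$,
\[
\min\{|\psi(b)|,N\}\le A\bigl(d_G(b,\mathcal B_N)+d_G(b,\mathcal S)+1\bigr).
\]
\end{lemma}

\begin{proof}
Let $\kappa>0$ and $\nu=\kappa+1/N$. Matrices carry the operator norm, and implied constants are independent of $\kappa$, $N$ and the group elements involved. In $U(2)$, put $\mathsf D(t)=\operatorname{diag}(e^{i\kappa t},1)$, and let $\mathsf R$ be the real rotation through the angle $\pi/(2N)$.

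Assign $\mathsf R$ to each positive edge, $\mathsf R^{-1}$ to each negative edge, and $\mathsf D(\psi(Y,Y'))$ to every other edge $(Y,Y')$. This assignment is $G$-invariant, and reversing an edge inverts its matrix. In all three cases the matrix is $\mathsf D(\psi(Y,Y'))+O(\nu)$. Let $\rho(b)$ be the ordered product of the matrices along $[Y_0,bY_0]$. Then $\rho(b^{-1})=\rho(b)^{-1}$. We claim that
\begin{equation}\label{eq:quasirep}
\rho(b)\rho(b')=\rho(bb')+O(\nu).
\end{equation}

Indeed, $\rho(b)\rho(b')\rho(bb')^{-1}$ is the product around a triangle of standard paths. If the two sides at a corner share another vertex, then by (a) they agree up to that vertex. Deleting the common part leaves a smaller standard triangle and changes the product at most by a unitary conjugation. Repeat until the sides meet only at the corners. By (b), at most nine edges remain. The sum of $\psi$ over a closed path of at most nine edges is bounded, because $\psi$ is a quasimorphism. So the product is $I+O(\nu)$, which proves \eqref{eq:quasirep}.

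Choose a representative of each of the finitely many conjugacy classes of generators of $G$. Each has $\rho=I+O(\nu)$, and by \eqref{eq:quasirep} so does every conjugate. Hence
\begin{equation}\label{eq:rholip}
\norm{\rho(b)-\rho(b')}=O\bigl(\nu\,d_G(b,b')\bigr).
\end{equation}

Let $\mathbf e=(0,1)\in\mathbb C^2$. By \eqref{eq:oneedge}, $\rho(z)=\mathsf D(\psi(z))+O(\nu)$ for $z\in\mathcal S\cup\mathcal Z$. In particular,
\[
\rho(\sigma)\mathbf e=\mathbf e+O(\nu)\qquad(\sigma\in\mathcal S).
\]
By \eqref{eq:fpath}, $\rho(f^n)=\mathsf R^n$. When $n$ is an odd multiple of $N$, this matrix exchanges the two coordinate lines, so $\mathsf R^n\mathsf D(t)\mathsf R^{-n}\mathbf e=e^{i\kappa t}\mathbf e$. Also $\rho=I$ on $\Pi$. For $b'$ as in \eqref{eq:BN}, conjugation invariance of $Q$ gives $\psi(b')=\sum_i\psi(z_i)+O(1)$. Therefore
\[
\rho(b')\mathbf e=e^{i\kappa\psi(b')}\mathbf e+O(\nu)\qquad(b'\in\mathcal B_N).
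\]

Given $b$, take $\sigma\in\mathcal S$ and $b'\in\mathcal B_N$ nearest to it. By \eqref{eq:rholip} and the Lipschitz property of $\psi$,
\[
|e^{i\kappa\psi(b)}-1|=O(\nu)\bigl(d_G(b,\mathcal B_N)+d_G(b,\mathcal S)+1\bigr).
\]
We may assume $\psi(b)\ne0$, and choose $\kappa=\pi/|\psi(b)|$. The left side is then $2$, while $\nu\le(\pi+1)/\min\{|\psi(b)|,N\}$.
\end{proof}

\section{The displacement estimate}\label{sec:proof}

\begin{proof}[Completion of the proof of Proposition~\ref{prop:main}]
In Section~\ref{sec:link}, take $m$ so large that
\[
(m-3)/k\ge1-\eps,\qquad80/k\le\eps.
\]
The class $f$ is a product of Dehn twists about curves in $W$. Realize these twists by area-preserving maps supported in thin annuli in $\Int\Sigma$ that miss the disks $D_j$ and the circles $\alpha_i$. Their product is an area-preserving diffeomorphism $F$ representing $f$. It need not be Hamiltonian.

Let $D$ bound both the defect of $\psi$ and $\sup|\psi-Q|$. Choose $\delta>0$ so small that
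\[
[s_j-\delta,s_j+\delta]\subset I_j\ \ \text{for all }j,\qquad
7\delta D\le3,\qquad2\delta A\le\eta/2,
\]
and that $2\delta\psi$ is $\eta/2$-Lipschitz. For $h\in V$, let $H_h$ be the function of $p$ given by
\[
H_h(s_j+t\delta v_j)=h(t)\qquad(0<t<1,\ v_j\ne0),
\]
and equal to zero elsewhere on $\Sigma$. Put
\[
H_{n,h}=H_h\circ F^{-n},\qquad\gamma=\frac\delta{2k},\qquad m'=\#\{j:v_j\ne0\}\ge m-3.
\]
These Hamiltonians are linear in $h$, have norm $\norm h$, and Poisson commute for fixed $n$.

Let $N,n_i,h_i$ be as in the proposition. Set $H=H_{n_1,h_1}\#\cdots\#H_{n_4,h_4}$ and $h=\sum_ih_i$, and fix $t\in(0,1)$.

\emph{Step 1: one factor.}
Since $F$ is the identity near the disks $D_j$ and the circles $\alpha_i$, Lemma~\ref{lem:radial} applies to the disk $F^n(\mathbb D)$, with $f^nJ_jf^{-n}$ in place of $J_j$. We have
\[
t\delta\,\psi(f^nJ_1^{l_1}\cdots J_m^{l_m}f^{-n})\le\sum_jl_j\,t\delta v_j+\delta D.
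\]
Taking $t_j=t\delta v_j$ in that lemma gives
\[
c_{t\delta\psi}(H_{n_i,h_i})\le m'h_i(t)+9+\delta D.
\]

\emph{Step 2: the product.}
Put $U=\frac\eta2d_G(\cdot,\mathcal B_N)$ and $w=U+t\delta\psi$. Both are weights. If $b_i\in\Lab(H_{n_i,h_i})$, then $b_1b_2b_3b_4\in\mathcal B_N$, so
\[
w(b_1b_2b_3b_4)\le\sum_it\delta\psi(b_i)+3\delta D.
\]
Lemma~\ref{lem:triangle} and Step 1 give $c_w(H)\le m'h(t)+39$.

\emph{Step 3: truncation.}
Put $M=\delta N$, so that $k\norm H\le k\gamma N<M$. The weights
\[
w_1=U+\min(2t\delta\psi,0),\qquad w_2=U-2M
\]
satisfy the hypotheses of Lemma~\ref{lem:trunc}. The first two are clear, and the third holds because $\min(w_1,w_2)\le\frac12(w_1+w_2)\le w-M$. By Lemma~\ref{lem:transverse},
\[
\max(w_1,w_2)\ge U-2\delta\min\{|\psi|,N\}\ge-w_C-\eta/2.
\]
As $\eta<1$, we conclude that
\[
c_{-w_C}(H)\le c_w(H)+\eta/2\le m'h(t)+40.
\]

\emph{Step 4: conclusion.}
Since $t$ was arbitrary, $c_{-w_C}(H)\le m'\min h+40$. The inverse $\overline H$ is the product of the Hamiltonians $H_{n_i,-h_i}$ in reverse order, so also $c_{-w_C}(\overline H)\le-m'\max h+40$. Lemma~\ref{lem:distance} yields
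\[
\dL(\phi_H(C),C)\ge\frac{m'}k\norm h-\frac{80}k\ge(1-\eps)\norm h-\eps.\qedhere
\]
\end{proof}

\section{Quasimorphisms on the sphere}\label{sec:qm}

Let $\Sigma=S^2$ and $0<a\le1/2$. Take a link formed by the boundaries of $k>2/a$ disjoint disks of area $q$, where $1/(k+1)<q<1/k$, and define $\eta$ by \eqref{eq:eta}. Now $\Pi$ is trivial, so every homogeneous quasimorphism on $G$ becomes a weight after multiplication by a small positive constant. In this section $Q$ denotes any homogeneous quasimorphism that is a weight.

\subsection{Duality}

\begin{lemma}\label{lem:duality}
For every $H$, $c_Q(H)+c_Q(\overline H)\le3/2$.
\end{lemma}

\begin{proof}
We first recall the ring $HF$. It is an algebra over $\mathbb C[\zeta^{\pm1}]$, where $\zeta$ has degree two and acts by recapping. By \cite[\S\S5 and~7]{CHMSS22}, it is the Floer cohomology of a monotone torus with disk potential $x_1+\dots+x_k+(x_1\cdots x_k)^{-1}$, at the critical point $(1,\dots,1)$. The Hessian $(1+\delta_{ij})$ is nondegenerate, and $HF$ is the Clifford algebra of this Hessian, up to a scalar \cite{Cho05,BC12}. A nondegenerate complex Clifford algebra has no nonzero proper $\mathbb Z/2$-graded two-sided ideal. So for each nonzero homogeneous $e\in HF$ there are homogeneous classes $e_i',e_i''$ with
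\begin{equation}\label{eq:simple}
1=\sum_ie_i'\,e\,e_i'',\qquad\deg e_i'+\deg e_i''=-\deg e.
\end{equation}
Moreover, \eqref{eq:recap} for a small Hamiltonian shows that every homogeneous class $e'$ satisfies
\begin{equation}\label{eq:zero}
c_0(e';0)\le\tfrac q2(k-\deg e').
\end{equation}

We may assume that $H$ is nondegenerate. Poincar\'e duality identifies $CF(\overline H)$ with the dual complex of $CF(H)$; see \cite{LZ18}. On generators it is induced by reversing chords and their caps. It negates the action, including the diagonal term, and replaces $\ind$ by $k-\ind$. It also inverts labels, so it negates the $Q$-level of each generator.

Let $\xi$ be a cycle representing the unit, and let $E$ be the span of the generators of degree zero and $Q$-level less than $c_Q(H)$. Then $\xi\notin E+\operatorname{im}\partial$. Choose a linear functional in degree zero that vanishes on $E+\operatorname{im}\partial$ but not on $\xi$. It is a cycle in $CF(\overline H)$ representing a nonzero class $e$ of degree $k$, and
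\[
c_Q(e;\overline H)\le-c_Q(H).
\]
Apply Lemma~\ref{lem:triangle} to each term of \eqref{eq:simple}, with Hamiltonians $0,\overline H,0$ and weights $0,Q,0$. By \eqref{eq:zero},
\[
c_Q(\overline H)\le c_Q(e;\overline H)+\tfrac32kq\le-c_Q(H)+\tfrac32.\qedhere
\]
\end{proof}

\subsection{Construction and vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
Let $D$ be the defect of $Q$. Lemma~\ref{lem:triangle} gives
\[
c_Q(H\#H')\le c_Q(H)+c_Q(H')+D.
\]
Together with Lemma~\ref{lem:duality}, it also gives
\[
c_Q(H)\le c_Q(H\#H')+c_Q(\overline{H'})+D\le c_Q(H\#H')-c_Q(H')+D+\tfrac32.
\]
So $c_Q$ is a quasimorphism on the group of Hamiltonians. Let $\mu_Q$ be the homogenization of $c_Q-c_0$.

If $\phi_H$ is the identity near the $k$ disks, every chord has label $[\phi_H]$, and the same applies to its powers. Hence
\begin{equation}\label{eq:extends}
\mu_Q(H)=Q([\phi_H]).
\end{equation}
In particular $\mu_Q$ vanishes on the kernel of $H\mapsto\phi_H$, and so descends to $\Ham(S^2)$.

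By \eqref{eq:lip}, $|c_Q(H)-c_0(H)|\le k\norm H$. Thus $|\mu_Q(\phi)|\le k\,\dH(\phi,\mathrm{id})$. Apply this to $\phi_2^{-n}\phi_1^n$, use $\dH(\phi_1^n,\phi_2^n)\le n\,\dH(\phi_1,\phi_2)$, divide by $n$, and let $n\to\infty$. This shows that $\mu_Q$ is $k$-Lipschitz.

Fix an essential curve $\ell$ in $S^2\setminus P$ that is disjoint from the link, and let $d_{\mathcal C}$ be the metric of the curve graph. The counting quasimorphisms of Bestvina--Fujiwara \cite{BF02} give an infinite-dimensional space of homogeneous quasimorphisms $Q$ on $G$ with
\begin{equation}\label{eq:BF}
|Q(b)|\le A_Q\bigl(d_{\mathcal C}(\ell,b\ell)+1\bigr)\qquad(b\in G).
\end{equation}
Every element of $G$ has a power that fixes each marked point. This power is a product of Dehn twists, so it is represented by a Hamiltonian map equal to the identity near the disks. By \eqref{eq:extends}, linearly independent $Q$ therefore give linearly independent $\mu_Q$.

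It remains to show that \eqref{eq:BF} forces $\mu_Q$ to vanish on the stabilizer of an $a$-balanced circle $C$. Since $\mu_Q$ is conjugation invariant and $2q<a$, we may assume that each side of $C$ contains two of the disks and that $C$ is transverse to $\ell$. The remaining disks may meet $C$.

Suppose $\phi_H(C)=C$, and let $b=[\Gamma_1\phi_H\Gamma_0]$ be the label of a chord $x$. Choose a circle $C'$ that avoids $x(0)$ and is so close to $C$ that both $C'$ and $\phi_H(C')$ are $C^1$-close to $C$. The curves
\[
\ell'=\Gamma_0^{-1}(C'),\qquad b\ell'=\Gamma_1\phi_H(C')
\]
have at least two marked points on each side, so they are essential. The maps $\Gamma_i$ preserve $\ell$, so each of these curves meets $\ell$ in $\#(C\cap\ell)$ points. Intersection numbers bound distances in the curve graph. Hence
\[
d_{\mathcal C}(\ell,b\ell)\le d_{\mathcal C}(\ell,b\ell')+d_{\mathcal C}(\ell',\ell)
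\]
is bounded independently of $H$ and $x$. By \eqref{eq:BF} and Lemma~\ref{lem:triangle}, $c_Q-c_0$ is bounded on the subgroup of all such $H$. Its homogenization $\mu_Q$ vanishes there.

Finally, a map supported in a disk of area less than $1/2$ preserves an equator. So every quasimorphism in the statement vanishes on all such maps. By the criterion of Entov--Polterovich--Py \cite{EPP12}, a homogeneous quasimorphism on $\Ham(S^2)$ that vanishes on all maps supported in disks of sufficiently small area is $C^0$-continuous.
\end{proof}

\end{document}
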